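\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\Av}{\operatorname{Av}}

\title[Large data for the modified Zakharov-Kuznetsov equation]{Large data global well-posedness and scattering for the modified Zakharov-Kuznetsov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The defocusing modified Zakharov-Kuznetsov equation on $\R^d$, $d\ge3$, is known to be globally well-posed for small data of critical regularity $s_c=d/2-1$. We treat large data. If $d=4$, every datum in the critical space gives a global solution which scatters. If $d\ge5$, the same is true of every solution whose critical norm stays bounded. If $d=3$, we prove scattering with polynomial bounds for all data in $H^s$, $s>s_c$. The key tool is a Morawetz estimate in the transverse variables, whose weight is fitted to the solution by optimal transport.
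\end{abstract}
\maketitle

\section{Introduction}
This paper studies the Cauchy problem
\begin{equation}\label{mZK}
\begin{cases}
\partial_tu+\partial_{x_1}\Delta u=\partial_{x_1}(u^3),\quad (t,x)\in\R\times\R^d,\\
u(0,\cdot)=u_0,
\end{cases}
\end{equation}
for real valued $u$ and $d\ge3$. This is the modified Zakharov-Kuznetsov equation, a multi-dimensional analogue of the modified KdV equation. Its quadratic version comes from plasma physics \cite{ZK,LLS}. The flow conserves the $L^2$ norm and the energy
\[
E(u)=\int e(u)\,dx,\qquad e(u)=\tfrac12|\nabla u|^2+\tfrac14u^4,
\]
so the equation is defocusing. The scaling $u\mapsto\lambda u(\lambda^3t,\lambda x)$ preserves the $\dot H^{s_c}$ norm, where $s_c=d/2-1$.

For the two-dimensional problem see \cite{RV,Ki,CK}, and for other powers in higher dimensions see \cite{Gr15,HK,LRa}. For $d=3$, Gr\"unrock \cite{Gr14} proved local well-posedness for $s>1/2$, which gives global solutions for $s\ge1$. Kinoshita \cite[Theorem 1.2]{Ki} reached the critical index: for all $d\ge3$, \eqref{mZK} is globally well-posed for \emph{small} data in $H^{s_c}(\R^d)$. Our purpose is to remove the smallness assumption.

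Solutions are defined in Section 2. They are unique and depend continuously on the data. Put $U(t)=e^{-t\partial_{x_1}\Delta}$. We say that $u$ \emph{scatters} in a space if $U(-t)u(t)$ converges there as $t\to\pm\infty$. The results are the following.

\begin{thm}\label{th1}
Let $d=4$, so that $s_c=1$. For every $u_0\in\dot H^1(\R^4)$ the solution of \eqref{mZK} is global, scatters in $\dot H^1$, and satisfies $\|u\|_{L^7(\R\times\R^4)}\le C(\|u_0\|_{\dot H^1})$. Moreover, \eqref{mZK} is globally well-posed in $H^s(\R^4)$ for all $s\ge s_c$, and all solutions scatter in $H^s$.
\end{thm}

\begin{thm}\label{th2}
Let $d\ge4$, and let $u$ be a maximal solution with $\sup_t\|u(t)\|_{\dot H^{s_c}}\le A$. Then $u$ is global, scatters in $\dot H^{s_c}$, and $\|u\|_{L^{d+3}(\R\times\R^d)}\le C(A)$. If $u_0\in H^s$ with $s\ge s_c$, then $u$ scatters in $H^s$.
\end{thm}

\begin{thm}\label{th3}
Let $d=3$ and $s>s_c=1/2$. Then \eqref{mZK} is globally well-posed in $H^s(\R^3)$, all solutions scatter in $H^s$, and $\|u\|_{L^6(\R\times\R^3)}\le(2+\|u_0\|_{H^s})^{C(s)}$.
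\end{thm}

Thus for $d=4$ the theorem of \cite{Ki} holds with no restriction on the data. We do not obtain this in the other dimensions. For $d=3$ the endpoint $s=1/2$ is left open. For $d\ge5$ the equation is energy supercritical, and the bound on the critical norm remains a hypothesis.

Let us comment first on the key estimate, Theorem \ref{key}. For the generalized KdV equation, large data scattering \cite{Do,FLPV} rests on Tao's formula \cite{Ta}, which says that energy travels faster than mass. Here this fails already for free waves, whose speed in the $x_1$ direction is not a function of $|\xi|$. We use instead an identity of Lin-Strauss type \cite{LiS} in two transverse variables. Its weight must follow a solution whose position is unknown. We obtain such a weight from a dual form of Serre's compensated integrability \cite{Se}, using optimal transport as he does.

Theorem \ref{th1} follows from Theorem \ref{th2} by conservation of energy. The proof of Theorem \ref{th2} follows the compactness scheme of Kenig and Merle \cite{KM}. To apply the key estimate, we need a minimal counterexample of finite mass. For $d\ge5$ we adapt the decay argument of Killip and Visan \cite{KV}. For $d=4$ we use a one-sided inequality for Tao's functional.

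For Theorem \ref{th3} we combine the key estimate with almost conservation of the low frequency energy, in the spirit of \cite{CKSTT}. The pairing of the low frequency energy density with a high frequency wave is used for the Schr\"odinger equation by Wang \cite{Wa}, who credits related ideas, including an induction on frequency, to Su and Zhao.

Section 2 contains the function spaces and the local theory, and Section 3 the key estimate. Theorems \ref{th1} and \ref{th2} are proved in Section 4, and Theorem \ref{th3} in Section 5.

\medskip
We write $x=(x_1,y)$, $\xi=(\xi_1,\eta)$, $\partial_j=\partial_{x_j}$ and $\|\cdot\|_p=\|\cdot\|_{L^p(\R^d)}$. The constants $c,C>0$ may change from line to line, and depend on $d$ and the regularity exponents. The letters $N,M,K,\delta,\kappa$ denote elements of $2^{\mathbb Z}$. Fix an even $\psi\in C_0^\infty((-2,2))$ with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$. Let $P_{\le N}$ have symbol $\psi(|\xi|/N)$, and put $P_N=P_{\le N}-P_{\le N/2}$, $P_{>N}=1-P_{\le N}$, $u_N=P_Nu$, $u_{\le N}=P_{\le N}u$. Finally, $P_{N,\delta}$ is $P_N$ times the multiplier $\psi(\xi_1/\delta)-\psi(2\xi_1/\delta)$. It vanishes unless $\delta\lesssim N$.

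\section{Preliminaries}
We work with the space $V^2$ adapted to $U(t)$, see \cite{HHK}.

\begin{defn}
For an interval $I$ and a right-continuous $v:I\to L^2$, let
\[
\|v\|_{V(I)}=\sup_t\|v(t)\|_2+\sup_{t_0<\dots<t_m}\Bigl(\sum_k\|U(-t_k)v(t_k)-U(-t_{k-1})v(t_{k-1})\|_2^2\Bigr)^{1/2}.
\]
We also put
\[
\|v\|_{X^\sigma(I)}^2=\sum_NN^{2\sigma}\|v_N\|_{V(I)}^2,\qquad
\|v\|_{Z(I)}^{d+3}=\sum_N\|v_N\|_{L^{d+3}(I\times\R^d)}^{d+3},\qquad X=X^{s_c}.
\]
Let $\D(F)(t)=\int_{t_0}^tU(t-t')\partial_1F(t')\,dt'$, where $t_0$ is the initial time. A \emph{solution} is a function $u\in C(I;\dot H^{s_c})$ with finite $X$ norm on compact subintervals, such that $u=U(t-t_0)u(t_0)+\D(u^3)$. It is \emph{smooth} if it lies in $C(I;H^k)$ for all $k$.
\end{defn}

We need two facts about $V$. By duality in the definition,
\begin{equation}\label{dual}
\|P_N\D(F)\|_{V(I)}\lesssim\sup_{\|z\|_V\le1}\Bigl|\int_I\int F\,\partial_1z_N\,dx\,dt\Bigr|.
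\end{equation}
By \cite[Proposition 2.5]{HHK}, every $v$ with $\|v\|_V\le1$ has an expansion
\begin{equation}\label{atoms}
v=\sum_{n\ge0}\ \sum_{k\lesssim4^n}\chi_{I_{n,k}}(t)U(t)f_{n,k},\qquad\|f_{n,k}\|_2\lesssim2^{-n},
\end{equation}
where the intervals $I_{n,k}$ are disjoint for fixed $n$.

\begin{lem}\label{kernel}
Let $\beta=d/2-1/6\ge4/3$. The kernel of $U(t)P_{N,\delta}$ is bounded by
\[
C\delta N^{d-1}(1+\delta N^2|t|+\delta|x_1|)^{-\beta}.
\]
The same holds for $U(t)P_{N,\delta}^2$, and each factor $\partial_1$ multiplies the bound by $\delta$.
\end{lem}
\begin{proof}
By scaling, $N=1$. With $\xi_1=\delta\zeta$, the phase is $\delta x_1\zeta+y\cdot\eta+\delta t(\zeta|\eta|^2+\delta^2\zeta^3)$, where $|\zeta|\sim1$. If $|x_1|\gg|t|$ we integrate by parts in $\zeta$. Otherwise we need decay in $\delta|t|$.

The Hessian determinant of $\zeta|\eta|^2+\delta^2\zeta^3$ is $(2\zeta)^{d-2}(12\delta^2\zeta^2-4|\eta|^2)$. For small $\delta$ it is bounded away from zero, and stationary phase gives $(\delta|t|)^{-d/2}$. For $\delta\sim1$ we argue as in \cite{LS}. After removing a convolution with a Schwartz function, only the cutoff in $\xi_1$ remains. The $\eta$ integral gives the amplitude $|t\xi_1|^{-(d-1)/2}$ and the phase $x_1\xi_1+t\xi_1^3-|y|^2/(4t\xi_1)$. Its third derivative has modulus at least $6|t|$, so van der Corput's lemma gives a further factor $|t|^{-1/3}$.
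\end{proof}

\begin{lem}
Let $2<p,q<\infty$ and $\gamma(p,q)=\frac d2-\frac1p-\frac{d+2}q$. Then
\begin{align}
\|v_N\|_{L^p_{x_1}L^q_{t,y}}&\lesssim N^{\gamma(p,q)}\|v_N\|_V&&\text{if }\tfrac1p+\tfrac1q\le\tfrac12,\label{S1}\\
\|\partial_1v_N\|_{L^p_{x_1}L^q_{t,y}}&\lesssim N^{1+\gamma(p,q)}\|v_N\|_V&&\text{if }\tfrac3{4p}+\tfrac1q<\tfrac12,\label{S2}\\
\|v_N\|_{L^p_tL^\infty_x}&\lesssim N^{d/2-3/p}\|v_N\|_V.\label{S3}
\end{align}
\end{lem}
\begin{proof}
By \eqref{atoms} and scaling, it suffices to treat free waves with $N=1$. We use the $TT^*$ argument. Summing Lemma \ref{kernel} over $\delta$, the kernel is $O(\LR{|t|+|x_1|}^{-\theta})$, with $\theta=1$ for \eqref{S1} and \eqref{S3}, and $\theta=4/3$ for \eqref{S2}. This gives \eqref{S3}. For fixed $x_1$, convolution in $(t,y)$ with the kernel is bounded on $L^2$, since $\partial_{\xi_1}(\xi_1|\xi|^2)\sim1$. Its norm from $L^{q'}$ to $L^q$ is therefore $O(\LR{x_1}^{-\theta(1-2/q)})$. The Young and Hardy-Littlewood-Sobolev inequalities in $x_1$ finish the proof.
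\end{proof}

In particular $\|v\|_Z+\|v\|_{L^{d+3}_{t,x}}\lesssim\|v\|_X$ and $\|v\|_{L^4_{t,x}}\lesssim\|v\|_{X^{(d-3)/4}}$. H\"older's inequality between $L^4$ and $L^\infty$ gives
\begin{equation}\label{inverse}
\|v\|_Z^{d+3}\lesssim\|v\|_X^4\Bigl(\sup_NN^{-1}\|v_N\|_{L^\infty_{t,x}}\Bigr)^{d-1}.
\end{equation}

Fix a small $\e_0=\e_0(d)>0$, and consider the two pairs $(1/p,1/q)$ given by
\[
\mathrm{hi}=(9\e_0,\tfrac12-10\e_0),\qquad\mathrm{lo}=(\tfrac12-11\e_0,10\e_0).
\]
Let $[v_N]$ be the larger of the two numbers $N^{s_c-\gamma(p,q)}\|v_N\|_{L^p_{x_1}L^q_{t,y}}$, and let $[v]=\sup_N[v_N]$. Both pairs are interior to the range of \eqref{S1}. By interpolation, there is $\theta>0$ with
\begin{equation}\label{interp}
[v]\lesssim\|v\|_X^{1-\theta}\|v\|_Z^\theta.
\end{equation}

\begin{prop}
Let $N_1\ge N_2\ge N_3$ and $N\lesssim N_1$. Then
\begin{equation}\label{tri}
N^{s_c}\|P_N\D(u_{N_1}v_{N_2}w_{N_3})\|_V\lesssim\Bigl(\frac N{N_1}\Bigr)^{d-1}\Bigl(\frac{N_2N_3}{N_1^2}\Bigr)^{1/4}[u_{N_1}][v_{N_2}][w_{N_3}].
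\end{equation}
Consequently, for $\sigma\ge0$,
\begin{equation}\label{tri2}
\|\D(uvw)\|_{X^\sigma}\lesssim\|u\|_{X^\sigma}[v][w]+[u]\|v\|_{X^\sigma}[w]+[u][v]\|w\|_{X^\sigma}.
\end{equation}
\end{prop}
\begin{proof}
We use \eqref{dual} and H\"older's inequality. Note that $\gamma=-1+O(\e_0)$ near $\mathrm{hi}$ and $\gamma=s_c+\frac12+O(\e_0)$ near $\mathrm{lo}$. The four values of $\gamma$ in H\"older's inequality add up to $d-3$, so the resulting bounds are scale invariant.

\noindent\underline{Case 1: $N_1\sim N$.} Use $\mathrm{hi},\mathrm{lo},\mathrm{lo}$ for the three factors. This leaves the pair $(13\e_0,\frac12-10\e_0)$ for $\partial_1z_N$, which is allowed in \eqref{S2}. We obtain the factor $(N_2N_3/N^2)^{1/2+O(\e_0)}$.

\noindent\underline{Case 2: $N_1\sim N_2\gg N$.} Use $\mathrm{hi},\mathrm{hi},\mathrm{lo}$. This leaves $(\frac12-7\e_0,10\e_0)$, which is also allowed. We obtain $(N/N_1)^{d-1/2+O(\e_0)}(N_3/N_1)^{1/2+O(\e_0)}$.

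Summation with Schur's test gives \eqref{tri2}.
\end{proof}

\begin{prop}\label{local}
Let $A\ge2$, $\sigma\ge0$, $0\in I$, and $c_A=A^{-C}$ with $C=C(d,\sigma)$ large.

\textup{(i)} If $\|u_0\|_{\dot H^{s_c}}\le A$ and $\|U(t)u_0\|_{Z(I)}\le c_A$, there is a solution on $I$, and
\begin{equation}\label{pers}
\|u\|_{X^\sigma(I)}\lesssim\|u_0\|_{\dot H^\sigma}.
\end{equation}

\textup{(ii)} Every solution with $\sup_I\|u(t)\|_{\dot H^{s_c}}\le A$ and $\|u\|_{Z(I)}\le c_A$ obeys \eqref{pers}.

\textup{(iii)} Let $v=U(t)u_0+\D(v^3)+r$, with $\|v\|_{X(I)}\le L$ and $\|r\|_{X(I)}$ small in terms of $L$. Then the solution $u$ with datum $u_0$ exists on $I$, and $\|u-v\|_{X(I)}\le C(L)\|r\|_{X(I)}$.
\end{prop}
\begin{proof}
By \eqref{tri2}, $\|\D(u^3)\|_{X^\sigma}\lesssim[u]^2\|u\|_{X^\sigma}$ and
\[
\|\D(u^3-v^3)\|_X\lesssim([u]+[v])(\|u\|_X+\|v\|_X)\|u-v\|_X.
\]
On the ball $\|u-U(t)u_0\|_X\le c/A$ we have $[u]\lesssim c/A$ by \eqref{interp}, so (i) follows by contraction. For (ii), continuity of the norm in the endpoints of the interval gives $\|u\|_X\lesssim A$, so $[u]$ is small. The $X^\sigma$ norm is finite on compact subintervals by (i), and the nonlinear term can be absorbed. For (iii), split $I$ into $C(L)$ intervals on which $[v]\le c/L$, and use the difference estimate on each in turn.
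\end{proof}

Thus every $u_0\in\dot H^{s_c}$ has a unique maximal solution. By \eqref{tri2}, it depends continuously on $u_0$, also in $H^s$ for $s\ge s_c$. On compact intervals, solutions are limits of smooth ones, so mass and energy are conserved for data in $L^2$ and in $\dot H^1$ respectively. Subdividing and using (ii), we see that
\begin{equation}\label{criterion}
\sup_I\|u(t)\|_{\dot H^{s_c}}\le A,\ \ \|u\|_{Z(I)}\le L\quad\Longrightarrow\quad\|u\|_{X^\sigma(I)}\le C(A,L)\|u_0\|_{\dot H^\sigma}.
\end{equation}
In that case $U(-t)u(t)$ has limits in $\dot H^\sigma$ at the endpoints of $I$. Hence $u$ extends past a finite endpoint and scatters at an infinite one.

We record two more tools. By telescoping,
\begin{equation}\label{tele}
P_N(u^3)=P_N\sum_{K>N/16}u_K\bigl(u_{\le K}^2+u_{\le K}u_{\le K/2}+u_{\le K/2}^2\bigr),
\end{equation}
and therefore
\begin{equation}\label{prod}
\|P_N(u^3)\|_p\lesssim\sum_{K>N/16}\|u_K\|_2\|u_{\le K}\|_r^2,\qquad\tfrac1p=\tfrac12+\tfrac2r,\quad r\ge4.
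\end{equation}
Next, let $\partial_tw=\partial_1(-\Delta w+F)$ and $\Phi=\Phi(x_1)$. Integration by parts gives
\begin{equation}\label{mass}
\frac d{dt}\int\Phi w^2=-\int\Phi'\bigl(2(\partial_1w)^2+|\nabla w|^2\bigr)+\int\Phi'''w^2+2\int\Phi w\,\partial_1F.
\end{equation}
If $F=w^3+\mathcal R$, it also gives
\begin{equation}\label{energy}
\begin{split}
\frac d{dt}\int\Phi e(w)={}&-\int\Phi'j(w)+\int\Phi'''\bigl(\tfrac12(\partial_1w)^2+\tfrac14w^4\bigr)\\
&+\int\Phi\bigl(\nabla w\cdot\nabla\partial_1\mathcal R+w^3\partial_1\mathcal R\bigr),
\end{split}
\end{equation}
where $j(w)=\frac12(\Delta w)^2+|\nabla\partial_1w|^2+3w^2|\nabla w|^2+3w^2(\partial_1w)^2+\frac12w^6$.

\section{Proof of the key estimate}
\begin{thm}\label{key}
Let $d\ge3$, $s\ge s_c$, $s>1/2$ and $A,L\ge2$. Let $u$ be a smooth solution on $[0,L]$. Suppose that $\sup_t\|u(t)\|_{H^s}\le A$, and that $\|u\|_{L^4(J\times\R^d)}\le A$ for all intervals $J$ with $|J|\le1$. Then
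\[
\int_0^L\|u(t)\|_3^3\,dt\le A^CL^{1-c}.
\]
\end{thm}

We first construct the weight.

\begin{lem}\label{weight}
For every bounded open set $\Omega\subset\R^2$ there is $a\in C^{1,1}_{loc}(\R^2)$ such that $0\le D^2a\le\mathrm{Id}$, $|\nabla a|\le|\Omega|^{1/2}$, and $\Delta a\ge1$ almost everywhere in $\Omega$.
\end{lem}
\begin{proof}
Let $B$ be the disc centred at $0$ with $|B|=|\Omega|$. By the theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{Vi}, there is a convex function $a_0$ with $\nabla a_0\in B$ and $\det D^2a_0=1$ a.e.\ in $\Omega$, where $D^2$ is the pointwise Hessian. Replacing $a_0$ by the supremum of its tangent planes at such points, we may assume that it is $|\Omega|^{1/2}$-Lipschitz on $\R^2$.

Let $g$ be the convex envelope of $|y|^2/2-a_0$, and put $a=|y|^2/2-g$. Then $D^2a\le\mathrm{Id}$, and
\[
a(y)=\max\Bigl\{\sum_{i=1}^3\theta_i\bigl(a_0(y+z_i)-\tfrac12|z_i|^2\bigr):\ \theta_i\ge0,\ \sum\theta_i=1,\ \sum\theta_iz_i=0\Bigr\}.
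\]
Hence $a$ is convex and $|\Omega|^{1/2}$-Lipschitz, and $a\ge a_0$.

Consider $y\in\Omega$ where both functions are twice differentiable and $\det D^2a_0=1$. If $a(y)=a_0(y)$, then $\Delta a(y)\ge\Delta a_0(y)\ge2$. Otherwise the maximum is attained at a nontrivial combination. Then $g$ is affine on a segment through $y$, so $D^2a(y)$ has the eigenvalue $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Since $\|u(t)\|_3\lesssim A$, we may assume that $L=T^2$ with $T$ a large integer. Put
\[
I_j=[jT,(j+1)T],\qquad\Gamma_n=\sup_{x_0}\int_n^{n+1}\!\!\int_{|x-x_0|\le1}u^4\,dx\,dt,\qquad b(t)=A\|u(t)\|_4^2.
\]
Let $\Av$ be the average over $1\le j\le T-1$. We have $\int_Jb^2\le A^6$ on unit intervals. Also $\|u^3(t)\|_{B^s_{1,\infty}}\lesssim b(t)$, by H\"older's inequality and \eqref{prod}. Fix a small $\alpha>0$, and let $\Pi$ have symbol $\psi(\xi_1/\delta_0)$, where $\delta_0\sim T^{-1/2+\alpha}$ is dyadic.

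\smallskip\noindent\underline{Step 1: the identity.}
Fix $j\ge1$ and $R\ge1$. For each of the $T$ unit intervals of $I_j$, choose a centre $x_0$ which attains half of $\Gamma_n$. Apply Lemma \ref{weight} to the union of the discs of radius $3R$ about the projections of these centres to the $(x_2,x_3)$ plane, and mollify at scale $R$. We get a convex $a(x_2,x_3)$ with $\Delta a\ge1$ on the chosen balls, and
\[
|\nabla a|\lesssim G:=RT^{1/2},\qquad|\nabla^ka|\lesssim R^{2-k}\quad(k\ge2).
\]
Let $v(t)=U(t-(j-1)T)\Pi u((j-1)T)$ and $w=u-v$. Then
\[
w(t)=(1-\Pi)u(t)+\partial_1\Pi\int_{(j-1)T}^tU(t-t')u^3\,dt'.
\]
So $W=\partial_1^{-1}w$ lies in every $H^k$, and $\partial_tW=-\Delta w+u^3$. The operator $\mathcal A=\nabla a\cdot\nabla+\frac12\Delta a$ is antisymmetric and commutes with $\partial_1$. Hence $\mathcal M=\LR{W,\mathcal Aw}=\int W\,\nabla a\cdot\nabla w$ satisfies
\begin{align*}
\tfrac12\mathcal M'&=\LR{-\Delta w+u^3,\mathcal Aw}\\
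&=\int D^2a(\nabla w,\nabla w)-\frac14\int(\Delta^2a)w^2+\frac14\int(\Delta a)u^4-\LR{u^3,\mathcal Av}.
\end{align*}
By convexity,
\begin{equation}\label{mor}
\sum_{jT\le n<(j+1)T}\Gamma_n\lesssim\max_{\partial I_j}|\mathcal M|+A^2TR^{-2}+\int_{I_j}|\LR{u^3,\mathcal Av}|\,dt.
\end{equation}

\smallskip\noindent\underline{Step 2: the boundary terms.}
Fix $t\in\partial I_j$, and put
\[
q_{N,\delta}=\delta^{-1}\LR N\|P_{N,\delta}w(t)\|_2^2,\qquad Q_0=\sum q_{N,\delta},\qquad Q_1=\sum\min(1,N)^2q_{N,\delta}.
\]
Multiplication by $\nabla a$ has norm $O(G)$ on $H^{1/2}_y$. Using Plancherel's theorem in $x_1$, and placing $\nabla_yw$ in $H^{-1/2}_y$, we get $|\mathcal M|\lesssim G(Q_0Q_1)^{1/2}$. The terms with $\delta\ge\delta_0$ contribute $O(A^2T^{1/2-\alpha})$ to $Q_0$ and $Q_1$.

For $\delta<\delta_0$ define
\[
f^i=\int_{I_i}U(-t')P_{N,\delta}\partial_1(u^3)\,dt',\qquad k(t)=\delta N^{d-1}(1+\delta N^2|t|)^{-4/3}.
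\]
Then $\|P_{N,\delta}w(t)\|_2\le\|f^{j-1}\|_2+\|f^j\|_2$, and Lemma \ref{kernel} gives
\begin{equation}\label{cross}
|\LR{f^i,f^{i'}}|\lesssim\delta^2\LR N^{-2s}\int_{I_i}\int_{I_{i'}}k(t-t')b(t)b(t')\,dt\,dt'.
\end{equation}
Note also that
\begin{equation}\label{tail}
\int k\lesssim N^{d-3},\qquad\int_{|t|\ge\tau}k\lesssim N^{d-3}(\delta N^2\tau)^{-1/3}.
\end{equation}
The $H^s$ bound, and \eqref{cross} with $i=i'$ and $s\ge s_c$, give
\begin{equation}\label{triv}
q_{N,\delta}\lesssim A^6\min\bigl(\delta^{-1}\LR N^{1-2s},\ \delta T\bigr).
\end{equation}
For fixed $N$, the sum over $\delta$ is $O(A^6T^{1/2}\LR N^{1/2-s})$. Since $\delta\lesssim N$, we obtain $Q_0\lesssim A^6T^{1/2}\log T$. By \eqref{triv} again, the terms of $Q_1$ outside the range
\begin{equation}\label{range}
T^{-\alpha}\le N\le T^\alpha,\qquad T^{-1/2-\alpha}\le\delta<\delta_0
\end{equation}
contribute $O(A^6T^{1/2-c})$.

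In the range \eqref{range} we use that $\sum_{i=0}^{T-1}f^i$ telescopes, and so has norm at most $2A$. Therefore
\[
\sum_i\|f^i\|_2^2\le4A^2+\sum_{i\ne i'}|\LR{f^i,f^{i'}}|.
\]
Let $\tau=T^{7/8}$. For $i\ne i'$ in \eqref{cross}, either $|t-t'|\ge\tau$, or both times are within $\tau$ of a multiple of $T$. Young's inequality and \eqref{tail} yield
\[
\frac1T\sum_i\|f^i\|_2^2\lesssim\frac{A^2}T+A^6\delta^2N^{d-3}\bigl(T(\delta N^2\tau)^{-1/3}+\tau\bigr).
\]
Thus $\Av q_{N,\delta}\lesssim A^6T^{3/8+C\alpha}$ in the range \eqref{range}. For small $\alpha$ we conclude that $\Av Q_1\lesssim A^6T^{1/2-c}$, and
\begin{equation}\label{bdry}
\Av\max_{\partial I_j}|\mathcal M|\lesssim A^6GT^{1/2-c}.
\end{equation}

\smallskip\noindent\underline{Step 3: the error term.}
Multiplication by $\nabla a$ and by $\Delta a$ has norm $O(G)$ and $O(1)$ on $B^s_{1,\infty}$. Hence
\[
\int_{I_j}|\LR{u^3,\mathcal Av}|\lesssim\sum_N(GN+1)E_N,\qquad E_N=\LR N^{-s}\int_{I_j}b(t)\|v_N(t)\|_\infty\,dt.
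\]
By \eqref{S3} with $1/p=1/2-\e$,
\[
E_N\lesssim A^4T^{1/2+\e}N^{(d-3)/2+3\e}\LR N^{-2s}.
\]
Choose $\e$ small in terms of $\alpha$ and $s$, and note that $2s-(d-1)/2\ge s-1/2>0$. Then $\sum_NE_N$, and the sum of $GNE_N$ over $N\notin[T^{-\alpha},T^\alpha]$, are $O(A^4GT^{1/2-c})$.

For the remaining $N$ we write
\[
v_N(t)=U(t)\Pi u_N(0)+\sum_{\delta\le\delta_0}\int_0^{(j-1)T}U(t-t')P_{N,\delta}\partial_1(u^3)\,dt'.
\]
The first term does not depend on $j$. By \eqref{S3} on $[0,T^2]$, it contributes $O(A^4T^{2\e+C\alpha})$ to $\Av E_N$. In the second term $t-t'\ge T$. By \eqref{tail}, its contribution is at most
\[
CA^6T\sum_{\delta\le\delta_0}\delta N^{d-3}(\delta N^2T)^{-1/3}\lesssim A^6T^{1/3+C\alpha}.
\]
So the average of the last term of \eqref{mor} also obeys the bound \eqref{bdry}.

\smallskip\noindent\underline{Step 4: conclusion.}
The average of \eqref{mor} is $O(A^6(RT^{1-c}+TR^{-2}))$. Take $R=T^{c/3}$, and use $\Gamma_n\le A^4$ on $I_0$. With a new $c$, we get $\sum_{n<L}\Gamma_n\lesssim A^6L^{1-c}$.

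Let $N\ge1$, and let $h_n$ be the supremum of $|u_{\le N}|$ on $[n,n+1]\times\R^d$. Both $h_n$ and $|\partial_tu_{\le N}|$ are $O(A^3N^{d+3})$. Moreover $\int_n^{n+1}|u_{\le N}(t,x)|^4dt\lesssim N^d\Gamma_n$ for every $x$. Hence $h_n^5\lesssim A^3N^{2d+3}\Gamma_n$. Since $\|P_{>N}u\|_3\lesssim AN^{d/6-s}$ and $\|u_{\le N}\|_3^3\le A^2h_n$,
\[
\int_0^L\|u\|_3^3\,dt\lesssim A^3N^{d/2-3s}L+A^CN^CL^{4/5}\Bigl(\sum_{n<L}\Gamma_n\Bigr)^{1/5}.
\]
As $s>d/6$, it remains to take for $N$ a small power of $L$.
\end{proof}

For $d\ge4$ we have $H^{s_c}\subset L^4$. By smooth approximation on $[0,L]$, every global solution which is bounded in $H^{s_c}$ then satisfies
\begin{equation}\label{key2}
\int_0^L\|u(t)\|_3^3\,dt=o(L)\qquad(L\to\infty).
\end{equation}

\section{Proof of Theorems \ref{th1} and \ref{th2}}
In this section $d\ge4$ and $\|\cdot\|$ is the $\dot H^{s_c}$ norm. A \emph{symmetry} is a translation composed with a dyadic scaling. Let $\mathcal L(A)$ be the supremum of $\|u\|_{Z(I)}$ over all solutions on compact intervals with $\sup_I\|u(t)\|\le A$. It is finite for small $A$. By \eqref{criterion}, Theorem \ref{th2} follows if it is always finite, and Theorem \ref{th1} then follows from conservation of energy. We therefore suppose that
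\[
A_c=\sup\{A:\mathcal L(A)<\infty\}<\infty,
\]
and seek a contradiction. Constants may depend on $A_c$.

\begin{lem}\label{PS}
Let $u_n$ be solutions on compact intervals $I_n\ni0$, with $\sup_{I_n}\|u_n(t)\|\le A_c+o(1)$ and $\|u_n\|_{Z(I_n)}\to\infty$. If $u_n(0)\rightharpoonup\phi\ne0$ in $\dot H^{s_c}$, then the convergence is strong.
\end{lem}
\begin{proof}
Suppose that $\|u_n(0)-\phi\|$ is bounded below along a subsequence. Let $v$ and $w_n$ be the solutions with data $\phi$ and $u_n(0)-\phi$. By the small data theory, $\|v(t)\|,\|w_n(t)\|\ge c_1>0$ at all times. Put $A'=(A_c^2-c_1^2/2)^{1/2}$. Let $J_n$ be the largest interval $\theta I_n$, $0\le\theta\le1$, on which $v$ and $w_n$ exist, are bounded by $A_c+1$ in $\dot H^{s_c}$, and have $Z$ norm at most $\mathcal L(A')+1$. By \eqref{criterion}, $\|w_n\|_{X(J_n)}$ is bounded and $v\in X(\bigcup J_n)$.

Extend $w_n$ outside $J_n$ by the free flow. Along a subsequence, the endpoints of $J_n$ converge in $[-\infty,\infty]$, and each $P_Nw_n$ converges locally uniformly. By Rellich's theorem, $w_n\to w$ in $L^3_{loc}$. The limit has finite $X$ norm and zero datum. It solves \eqref{mZK} on the limiting interval and the linear equation outside. Hence $w=0$.

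We claim that, for each $f$ with $\widehat f\in C_0^\infty(\R^d\setminus\{0\})$,
\begin{equation}\label{decouple}
\|\D(vw_n(v+w_n))\|_{X(J_n)}\to0,\qquad\sup_{t\in J_n}|\LR{U(-t)w_n(t),f}|\to0.
\end{equation}
In the first statement we may replace the first factor $v$ by one dyadic piece, by \eqref{tri2}. In the second we use Duhamel's formula. Both then concern the quadrilinear form estimated in \eqref{tri}, with one factor fixed and dyadically localized, and another equal to $w_n$. The coefficient in \eqref{tri} is summable when one of the four frequencies is fixed, so we may fix all four. Now approximate the fixed factor, in its Lebesgue norm, by a bounded function of compact support. Since $P_Nw_n\to0$ locally uniformly, \eqref{decouple} follows.

By Proposition \ref{local}(iii), $\|u_n-v-w_n\|_{X(J_n)}\to0$. The values $U(-t)v(t)$, $t\in\bigcup J_n$, form a precompact set in $\dot H^{s_c}$. So \eqref{decouple} gives
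\[
\|v(t)\|^2+\|w_n(t)\|^2\le A_c^2+o(1)\quad\text{uniformly on }J_n.
\]
For large $n$ both norms are at most $A'$, and both $Z$ norms are at most $\mathcal L(A')$. By maximality $J_n=I_n$. Then $\|u_n\|_{Z(I_n)}$ is bounded, a contradiction.
\end{proof}

Let $\mathcal C$ be the set of data whose maximal solution is bounded by $A_c$ in $\dot H^{s_c}$ and has infinite $Z$ norm in both time directions. It is invariant under the flow and the symmetries, and $0\notin\mathcal C$.

\begin{lem}
The set $\mathcal C$ is nonempty. There is a compact $\mathcal K\subset\mathcal C$ such that every solution in $\mathcal C$ can be written as
\[
u(t,x)=\lambda(t)\phi_t\bigl(\lambda(t)(x-x(t))\bigr),\qquad\phi_t\in\mathcal K,\quad\lambda(t)\in2^{\mathbb Z}.
\]
\end{lem}
\begin{proof}
Let $c_*=c_{A_c+2}$. By Proposition \ref{local}(ii) and \eqref{inverse}, an interval on which a solution bounded by $A_c+2$ has $Z$ norm $c_*$ contains a point with $|u_N(t,x)|\ge c_0N$.

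Take solutions bounded by $A_c+1/n$ whose $Z$ norms diverge, and choose such an interval with diverging $Z$ norm on both sides. After a time translation and a symmetry, $|P_1u_n(0,0)|\ge c_0$. By Lemma \ref{PS}, a subsequence of $u_n(0)$ converges, and by Proposition \ref{local}(iii) the limit lies in $\mathcal C$. The same argument shows that $\mathcal K_c=\{\phi\in\mathcal C:|P_1\phi(0)|\ge c\}$ is compact for each $c>0$.

It remains to bound $\sup_NN^{-1}\|P_N\phi\|_\infty$ from below on $\mathcal C$. Let $\phi_n\in\mathcal C$. After symmetries, $\phi_n=v_n(-t_n)$, where $v_n(0)\in\mathcal K_{c_0}$, $t_n\ge0$ and $\|v_n\|_{Z([-t_n,0])}\le c_*$. Along a subsequence $v_n(0)\to v(0)\in\mathcal C$. Choose $\tau$ with $\|v\|_{Z([-\tau,0])}=2c_*$. By stability $t_n<\tau$ for large $n$, so a subsequence of $\phi_n$ converges to a nonzero limit. This proves the lower bound.
\end{proof}

\begin{lem}\label{decay}
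Let $u$ be a solution in $\mathcal C$, and $m_M=\sup_{t\in I}\|u_M(t)\|_2$ for some interval $I$. If $m_M\lesssim M^c\sum_{K>M/16}m_K$ for $M\le1$, then $u(t)\in L^2$ and $\lambda$ is bounded above on $I$.
\end{lem}
\begin{proof}
Starting from $m_M\lesssim M^{-s_c}$, finitely many iterations give $m_M\lesssim\min(M^c,M^{-s_c})$. If $\lambda(t_n)\to\infty$, then $\|u_M(t_n)\|_2\to0$ for every $M$. So $\|u(t_n)\|_2\to0$, contrary to conservation of mass.
\end{proof}

\begin{lem}\label{global}
All solutions in $\mathcal C$ are global, and one of them has $\lambda(t)\ge1/2$ on $\R$.
\end{lem}
\begin{proof}
Suppose that the lifespan ends at a finite $T>0$. Lifespans are bounded below on $\mathcal K$, so $\lambda(t)\to\infty$ and $\|u_M(t)\|_2\to0$ as $t\to T$. Duhamel's formula from $T$, Bernstein's inequality and \eqref{prod} with $r=d$ give $m_M\lesssim TM^3\sum_{K>M/16}m_K$ on $[0,T)$. This contradicts Lemma \ref{decay}. Negative times are treated in the same way.

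Next we claim that for every $n$ there is $t_n$ such that $\lambda(t)\ge\lambda(t_n)/2$ for $|t-t_n|\le n\lambda(t_n)^{-3}$. If this fails for some $n$, iteration from $t=0$ produces times $\tau_k$ with $\lambda(\tau_k)\to0$ and $|\tau_k|\lambda(\tau_k)^3\le n$. Apply the symmetry which maps $u(\tau_k)$ into $\mathcal K$. It maps $u(0)$ into the image of $[-n,n]\times\mathcal K$ under the flow, a compact set not containing $0$. But these images of $u(0)$ tend weakly to $0$. This proves the claim. Normalize $u$ at the times $t_n$ and pass to a limit to obtain the required solution.
\end{proof}

For $d=4$ we need one more estimate. Put
\[
F_R(f)=\iint_{|x_1-x_1'|\le R}|P_{>1/R}f(x)|^2f(x')^6\,dx\,dx',\qquad R\in2^{\mathbb Z}.
\]
This is translation invariant, and $F_R(\lambda f(\lambda\,\cdot))=F_{\lambda R}(f)$.

\begin{lem}\label{tao}
If $d=4$, every solution on $[0,R^3]$ obeys $\int_0^{R^3}F_R(u(t))\,dt\le C(E(u))R^3$.
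\end{lem}
\begin{proof}
By scaling and Fatou's lemma, we may assume that $R=1$ and $u$ is smooth. Let $h=P_{>1}u$, so that $\|h\|_{H^1}\lesssim1$. For any translate $\Phi$ of $\tanh$,
\[
\int\Phi h\,\partial_1P_{>1}(u^3)=-\frac34\int\Phi'u^4+\int\partial_1(\Phi u_{\le1})u^3-\int\Phi h\,\partial_1P_{\le1}(u^3)=O(1).
\]
So $\frac d{dt}\int\Phi h^2=O(1)$ by \eqref{mass}. Together with \eqref{energy}, this gives
\[
\frac d{dt}\iint\tanh(x_1'-x_1)h(x)^2e(u)(x')\le C-\frac12\iint\operatorname{sech}^2(x_1'-x_1)h(x)^2u(x')^6.
\]
The functional on the left is bounded, and we integrate over $[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $u$ be the solution from Lemma \ref{global}. We contradict \eqref{key2}.

\smallskip\noindent\underline{Case 1: $d=4$.}
Let $R=2^n$. By Lemma \ref{tao} and the Hardy-Littlewood maximal inequality, there is $t_n\in[0,R^3/2]$ with
\[
\int_{t_n}^{t_n+L}F_R(u(t))\,dt\le CL\qquad\text{for all }0<L\le R^3/2.
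\]
Translate $t_n$ to $0$ and apply a symmetry, to get solutions $v_n$ with $v_n(0)\in\mathcal K$. They obey the same inequality with $R$ replaced by $\lambda(t_n)R\to\infty$. A subsequence converges in $\dot H^1$, locally uniformly in time, to a solution $v$ in $\mathcal C$. By Fatou's lemma,
\[
\int_0^L\|v(t)\|_2^2\|v(t)\|_6^6\,dt\le CL\qquad\text{for all }L>0.
\]
Since $v(t)\ne0$, the mass of $v$ is finite. It is conserved, so $\int_0^L\|v\|_6^6\lesssim L$, and \eqref{key2} applies to $v$. By compactness $\|v(t)\|_4\gtrsim1$. Therefore
\[
L\lesssim\int_0^L\|v\|_4^4\le\Bigl(\int_0^L\|v\|_3^3\Bigr)^{2/3}\Bigl(\int_0^L\|v\|_6^6\Bigr)^{1/3}=o(L),
\]
which is absurd.

\smallskip\noindent\underline{Case 2: $d\ge5$.}
By compactness and dispersion, $U(-t)u(t)\rightharpoonup0$ as $t\to\pm\infty$. Hence, as weak limits,
\begin{equation}\label{nowaste}
u(t)=\int_{-\infty}^tU(t-t')\partial_1(u^3)\,dt'=-\int_t^\infty U(t-t')\partial_1(u^3)\,dt'.
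\end{equation}
For $0<\theta\le1$ and $2/p_\theta=1+\theta$, Lemma \ref{kernel} and interpolation give
\begin{equation}\label{disp}
\|U(t)P_{M,\delta}\|_{L^{p_\theta}\to L^{p_\theta'}}\lesssim(\delta M^{d-1})^\theta(1+\delta M^2|t|)^{-\beta\theta}.
\end{equation}
Each time integration of this bound costs $(\delta M^2)^{-1}$, and each $\partial_1$ gains $\delta$. So the sums over $\delta$ below converge.

First take $\theta=3/d$, so that $\beta\theta>1$, and let $1/p=1/2+2/(d+1)$. Then $p\le p_\theta$ and $p_\theta'\le d$. By \eqref{nowaste}, \eqref{disp} and Bernstein's inequality,
\[
\|u_M(t)\|_d\lesssim M^\sigma\sup_{t'}\|P_M(u^3)(t')\|_p,\qquad\sigma=s_c-\tfrac2{d+1}\ge\tfrac76.
\]
Let $a(M)=\sup_t\sup_{K\le M}\|u_K(t)\|_d$. This is bounded and nondecreasing, and it tends to $0$ as $M\to0$ because $\lambda\ge1/2$. Since $\|u_{\le K}\|_{d+1}\lesssim K^{1/(d+1)}a(K)$, \eqref{prod} gives
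\[
a(M)\lesssim\sum_{K\ge M}(M/K)^{7/6}a(K)^2.
\]
Thus $B=\max_{M_1\le M\le M_0}a(M)/M$ satisfies $B\le Ca(M_0)B+C(M_0)$. Fixing $M_0$ small and letting $M_1\to0$, we get $a(M)\lesssim M$. Interpolation with $\|u_M\|_2\lesssim M^{-s_c}$ gives $\|u_M\|_{d-1}\lesssim\min(M^{1/2},M^{-1/(d-1)})$. So $u$ is bounded in $L^{d-1}$.

Next take $\theta=4/(d-1)$, so that $\beta\theta>2$. Pair the two expressions for $P_{M,\delta}u(t)$ given by \eqref{nowaste}. By \eqref{disp}, and \eqref{prod} with $r=d-1$,
\[
m_M^2\lesssim M^{d\theta-4}\sup_t\|P_M(u^3)\|_{p_\theta}^2\lesssim M^{4/(d-1)}\Bigl(\sum_{K>M/16}m_K\Bigr)^2.
\]
By Lemma \ref{decay} with $I=\R$, the solution is bounded in $H^{s_c}$ and $\lambda(t)\sim1$. Then $\|u(t)\|_3\gtrsim1$, contrary to \eqref{key2}.
\end{proof}

\section{Proof of Theorem \ref{th3}}
Let $d=3$. By \eqref{criterion} we may assume that $1/2<s<1$. In this section $u$ is a smooth solution on $I=[0,T]$. We begin with a conditional bound.

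\begin{prop}\label{poly}
If $A\ge2$ and $\sup_I\|u(t)\|_{H^s}\le A$, then $\|u\|_{X^0(I)}+\|u\|_{X^s(I)}\le A^C$.
\end{prop}
\begin{proof}
If $\|f\|_{H^s}\le A$, then Bernstein's inequality and \eqref{S1} give
\[
\|U(t)f_N\|_{L^6(J\times\R^3)}\lesssim A\min(1,N^3|J|)^{1/6}N^{1/2}\LR N^{-s}.
\]
So Proposition \ref{local}(i) applies when $|J|\le A^{-C}$. Hence the two norms are at most $A^C(1+|J|)$ on any $J\subset I$, and Theorem \ref{key} applies with $A^C$ in place of $A$.

Split $I$ into $A^C$ intervals $J$ with $\|U(t)u_0\|_{Z(J)}\le c_A/2$. We will choose powers $N_0\ll\tau\ll L$ of $A$, so it suffices to consider $|J|\ge L$. By Theorem \ref{key}, the first $L$ units of $J$ contain an interval $[t_1-\tau,t_1]$ on which $\int\|u\|_3^3\le A^C\tau L^{-c}$. The free wave
\[
g(t)=U(t-t_1)u(t_1)-U(t)u_0=\int_0^{t_1}U(t-t')\partial_1(u^3)\,dt'
\]
has $H^s$ norm at most $2A$. Let $t\ge t_1$. For $N\notin[N_0^{-1},N_0]$ use Bernstein's inequality. For the other $N$, split the integral at $t_1-\tau$ and use the kernel bound $N^4(1+N^3|t-t'|)^{-4/3}$. This gives
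\[
\sup_NN^{-1}\|g_N(t)\|_\infty\lesssim AN_0^{-c}+(AN_0)^C(\tau^{-1/3}+\tau L^{-c}).
\]
Choose $N_0,\tau,L$ in this order, so that \eqref{inverse} gives $\|g\|_{Z([t_1,\infty))}\le c_A/2$. Then Proposition \ref{local}(i) covers the part of $J$ after $t_1$.
\end{proof}

The $H^s$ norm is controlled by $\mathcal Q(f)=E(P_{\le1}f)+\|P_{>1}f\|_{\dot H^s}^2$ and the mass.

\begin{prop}\label{boot}
Let $C_1\ge1$, and let $\e$ be small in terms of $s$ and $C_1$. Suppose that $\|u_0\|_2\le\e^{-C_1}$, $\mathcal Q(u_0)\le\e^2$ and $\sup_I\mathcal Q(u(t))\le3\e^2$. Then $\sup_I\mathcal Q(u(t))\le2\e^2$.
\end{prop}

This implies Theorem \ref{th3}. Indeed, let $u_0$ be smooth with $\|u_0\|_{H^s}\le A$, $A\ge2$. The datum $N^{-1}u_0(x/N)$ has $\mathcal Q\lesssim A^4N^{1-2s}$ and $L^2$ norm at most $AN^{1/2}$. Take $N\sim A^C$, $C_1=4/(2s-1)$ and $\e=N^{-1/C_1}$. By continuity, $\mathcal Q\le2\e^2$ along the rescaled solution. Thus $\|u(t)\|_{H^s}\le A^C$ throughout the lifespan, and Proposition \ref{poly} applies. The theorem follows by approximation and \eqref{criterion}.

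We now assume the hypotheses of Proposition \ref{boot}. By Proposition \ref{poly},
\begin{equation}\label{crude}
\|u\|_{X^0(I)}+\|u\|_{X^s(I)}\le\e^{-C}.
\end{equation}
Let $\Lambda$ be a large absolute dyadic constant. We use finitely many levels $\kappa\le1$, chosen before $\e$, and implicit constants may depend on them.

\begin{defn}
An interval $J\subset I$ is \emph{$\kappa$-good} if
\begin{gather}
\sum_{K>\kappa}K^{2s}\|u_K\|_{V(J)}^2\le\e^{9/5},\label{G1}\\
\|v_Ku_{\le\kappa}\|_{L^2(J\times\R^3)}\le\e^{4/5}K^{-s}\|v_K\|_{V(J)}\quad\text{for all }v\text{ and all }K\ge\Lambda\kappa.\label{G2}
\end{gather}
\end{defn}

Put $s'=(1+s)/2$, $4/p=1-s'$ and $1/q=1/2-1/p$. Then $\gamma(p,q)=-s'$ and $\gamma(q,p)=s'$.

\begin{lem}\label{base}
There is $C_2$, independent of $\kappa$, such that for small $\e$ the interval $I$ is a union of at most $\e^{-C_2}$ consecutive $\kappa$-good intervals.
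\end{lem}
\begin{proof}
By \eqref{crude} and \eqref{S1}, $\|u\|_Z^6$ and $\|u_{\le\kappa}\|_{L^q_{x_1}L^p_{t,y}}^p$ are at most $\e^{-C}$ on $I$. Both are continuous and superadditive functions of the time interval, as $p\ge q$. So we can make both smaller than any given power of $\e$ by using $\e^{-C}$ intervals. By \eqref{tri2} and \eqref{interp}, we may then assume that $\|\D(u^3)\|_{X^s}\le\e$ on each of them. The free part contributes $O(\e^2)$ to \eqref{G1}, which follows. H\"older's inequality and \eqref{S1} give \eqref{G2}.
\end{proof}

Let $\kappa'=2^{10}\Lambda\kappa\le1$, $P=P_{\le\kappa'}$, $w=Pu$ and $\mathcal R=P(u^3)-w^3$. Then $E(w)\lesssim\e^2$ and $\|w\|_\infty\lesssim\e$. For $0\le\mu\le1$, the terms containing $\mathcal R$ in the identity for the density $e_\mu=e(w)+\mu w^2/2$ are, by \eqref{mass} and \eqref{energy},
\[
\mathcal S=\int H(w)\mathcal R\,dx,\qquad H(w)=\partial_1\bigl(\nabla\cdot(\Phi\nabla w)-\Phi(w^3+\mu w)\bigr).
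\]

\begin{lem}\label{gain}
Let $J$ be $\kappa$-good. Let $|\Phi(t,x_1)|\le1$, with Fourier support in $|\xi_1|\le2^{-7}\kappa'$ for each $t$. Then, with initial time in $J$,
\[
\sum_{K\ge\kappa'}K^{2s}\|P_K\D(u^3)\|_{V(J)}^2\lesssim\e^5,\qquad\int_J|\mathcal S|\,dt\lesssim\e^3.
\]
\end{lem}
\begin{proof}
By \eqref{S1}, $\|v_Ku_M\|_{L^2_{t,x}}\lesssim\min(1,M/K)^{s'}\|v_K\|_V\|u_M\|_V$. With \eqref{G1} and \eqref{G2}, this gives
\begin{equation}\label{bil}
\|v_Ku\|_{L^2(J\times\R^3)}\lesssim\e^{4/5}K^{-s}\|v_K\|_{V(J)},\qquad K\ge\Lambda\kappa.
\end{equation}
Since $v$ is arbitrary, $u$ may be replaced here by its spatial convolution with a measure of bounded total variation. By \eqref{dual}, \eqref{tele} and two applications of \eqref{bil},
\[
K^s\|P_K\D(u^3)\|_V\lesssim\e^{8/5}K\sum_{M>K/16}M^{-s}\|u_M\|_V\lesssim\e^{5/2}K^{1-2s}.
\]
This proves the first bound.

For the second, let $l=P_{\le2^{-7}\kappa'}u$ and $g=u-l$, so that $w=l+Pg$. Write $\mathcal R=\mathcal R_1+\mathcal R_2$, where $\mathcal R_1=3(P(l^2g)-l^2Pg)$ and $\mathcal R_2$ is at least quadratic in $g$. The Fourier transform of $\mathcal R_1$ vanishes for $|\xi|\le\kappa'/2$, and that of $H(l)$ is supported there. Hence
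\[
\mathcal S=\int(H(w)-H(l))\mathcal R_1+\int H(w)\mathcal R_2.
\]
Every term now contains two factors $g$. The derivatives of $\Phi$ are bounded, and all other derivatives and projections are convolutions with integrable kernels. In the terms of degree six, we bound two factors coming from $H$ in $L^\infty$, leaving two factors $g$. Each term is then bounded by
\[
C\sup_h\|g\,u(\cdot+h)\|_{L^2(J\times\R^3)}^2\lesssim\e^{17/5},
\]
by \eqref{bil} and \eqref{G1}.
\end{proof}

\begin{lem}\label{merge}
A union $J$ of at most $\e^{-1/2}$ consecutive $\kappa$-good intervals is $\kappa'$-good.
\end{lem}
\begin{proof}
Adding the Duhamel terms from Lemma \ref{gain}, the left side of \eqref{G1} at level $\kappa'$ is $O((\e+\e^{-1/2}\e^{5/2})^2)$. This proves \eqref{G1}.

For \eqref{G2}, let first $z=U(t)f_K$ be real, with $\|f_K\|_2\le1$ and $K\ge\Lambda\kappa'$. Take $\mu=\e^{2C_1+2}$, so that $\int e_\mu\lesssim\e^2$. Let $\chi\sim\kappa'\LR{\kappa'x_1}^{-2}$ have integral $1$, Fourier support in $|\xi_1|\le2^{-7}\kappa'$, and $|\chi''|\le C\kappa'^2\chi$. Such a function is obtained by mollifying $\LR{x_1}^{-2}$ with a nonnegative band-limited Schwartz function and rescaling. Let $\Theta(x_1)=\int_{-\infty}^{x_1}\chi$, and put
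\[
\mathcal I=\iint\Theta(x_1'-x_1)z(x)^2e_\mu(x')\,dx\,dx',\qquad\Xi(x_1)=\int\chi(x_1'-x_1)e_\mu(x')\,dx'.
\]
Let $\omega(x_1)$ be the convolution of $\chi$, or of its reflection, with a nonnegative function. Then $\omega(x_1+h)\le C\LR{\kappa'h}^2\omega(x_1)$. So Bernstein's inequalities hold in $L^2(\omega)$, with absolute constants:
\[
\int\omega|\nabla^2w|^2\le C\kappa'^2\int\omega|\nabla w|^2,\qquad K^2\int\omega z^2\le C\int\omega|\nabla z|^2.
\]
For small $\e$ we also have $\|w\|_\infty^2+\mu\le\kappa'^2$. Apply \eqref{mass} to $z$, and \eqref{mass}, \eqref{energy} to $w$. With absolute constants $c$ and $C$, we obtain
\[
\mathcal I'\ge(cK^2-C\kappa'^2)\int\Xi z^2\,dx-|\mathcal S|,
\]
where $\mathcal S$ is formed with $\Phi=\Theta*\int z^2dy$. We now fix $\Lambda$ so that $c\Lambda^2\ge2C$. Since $|\mathcal I|\lesssim\e^2$, and $\int_J|\mathcal S|\lesssim\e^{5/2}$ by Lemma \ref{gain},
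\[
\int_J\int\Xi z^2\,dx\,dt\lesssim\e^2K^{-2}.
\]
The function $w$ has frequencies $|\xi|\le2\kappa'$, and $y\in\R^2$. The Cauchy-Schwarz inequality in $\eta$, with weight $|\eta|^2+\mu$, and a reproducing kernel in $x_1$ give $w(x)^2\lesssim\log(1/\mu)\,\Xi(x_1)$. Hence
\[
\|zw\|_{L^2(J\times\R^3)}\lesssim B:=\e\log(1/\e)K^{-1}.
\]
For general $v$ with $\|v_K\|_V\le1$ we use \eqref{atoms}. The $n$-th layer has $L^4_{t,x}$ norm $O(2^{-n/2})$, and $\|w\|_{L^4_{t,x}}\le\e^{-C}$ by \eqref{crude}. Therefore, for small $\e$,
\[
\|v_Kw\|_{L^2(J\times\R^3)}\le C\sum_{n\ge0}\min(B,2^{-n/2}\e^{-C})\le\e^{4/5}K^{-s},
\]
where we used $s<1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{boot}]
Let $k=\lceil3C_2\rceil$, and apply Lemma \ref{base} with $\kappa=(2^{10}\Lambda)^{-k-1}$. Lemma \ref{merge} joins the intervals in groups of $\lfloor\e^{-1/2}\rfloor\ge\e^{-1/3}$. After $k$ steps, $I$ itself is good at level $(2^{10}\Lambda)^{-1}$. Now use Lemma \ref{gain} with $\kappa'=1$, $\Phi=1$ and $\mu=0$. On $I$, the norm $\|P_{>1}u\|_{\dot H^s}$ changes by $O(\e^{5/2})$, and $E(P_{\le1}u)$ changes by $O(\e^3)$. Hence $\mathcal Q(u(t))\le2\e^2$.
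\end{proof}

\end{document}
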